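\documentclass[11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{parskip}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{geometry}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^{d-1}}
\newcommand{\Skew}{\mathbb{R}^{d\times d}_{\mathrm{skew}}}
\newcommand{\sdist}{\mathbf{s}}
\newcommand{\dH}{\,d\mathcal{H}^{d-1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\II}{\mathrm{II}}
\let\div\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\Id}{Id}

\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

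\title[Surface diffusion in all dimensions]{Weak-strong uniqueness, stability and existence\\ for surface diffusion in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that smooth solutions to surface diffusion are unique and stable among weak solutions in every dimension.
This was known for curves in the plane and for stationary solutions.
Our weak solutions are oriented varifolds which need not have a mean curvature or satisfy density bounds, and we construct them globally in time from every set of finite perimeter and finite volume.
Weak-strong uniqueness holds already for initial surfaces of class $C^{1,\alpha}$.
Both the notion of solution and the calibration are based on skew-symmetric potentials of divergence-free vector fields.

\medskip
\noindent\textbf{Mathematics Subject Classification (MSC 2020)}:
53E40 (primary); 35A02; 35B35; 35D30; 49Q20 (secondary)
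\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A heated solid can change its shape by moving atoms along its own boundary.
In the model of Mullins~\cite{Mullins}, the flux $j$ of atoms on the boundary $\Sigma(t)$ of the body $\Omega(t)\subset\R^d$ is the negative gradient of the mean curvature, $j=-\nabla_{\Sigma(t)}H$.
Conservation of mass determines the normal velocity as $V=-\div_{\Sigma(t)}j$.
The result is the surface diffusion equation
\begin{equation}\label{eq:sd}
  V=\Delta_{\Sigma(t)}H\quad\text{on }\Sigma(t).
\end{equation}

Classical solutions exist for a short time in every dimension.
Escher, Mayer and Simonett~\cite{EMS} proved this for $C^{2,\alpha}$ initial surfaces, and LeCrone, Shao and Simonett~\cite{LSS} for $C^{1,\alpha}$ initial surfaces.
Solutions are global if they start near a sphere~\cite{EG,EMS} or near a strictly stable periodic surface~\cite{AFJM}.
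In general, however, the evolution by smooth sets breaks down.
Embedded curves can develop self-intersections~\cite{GigaIto}, and Wheeler~\cite{Wheeler} has recently constructed embedded surfaces in $\R^3$ that pinch off in finite time.
One therefore wants a class of weak solutions which exist for all times and agree with the classical solution as long as the latter exists.

Since~\eqref{eq:sd} has no comparison principle, the natural starting point is its gradient flow structure~\cite{CahnTaylor}.
Smooth solutions dissipate area at the rate
\begin{equation}\label{eq:dissipation}
  \frac{d}{dt}\mathcal{H}^{d-1}(\Sigma(t))
  =-\frac12\int_{\Sigma(t)}|j|^2\dH-\frac12\int_{\Sigma(t)}|\nabla_{\Sigma(t)}H|^2\dH.
\end{equation}
Kroemer and Laux~\cite{KL} used the corresponding inequality to define weak solutions among sets of finite perimeter.
Assuming a bound on the density ratios, they proved weak-strong uniqueness and stability when $d=2$, and in any dimension when the smooth solution is stationary.
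They did not address existence.
In another direction, Cicalese, Fusco, Julin and Kubin~\cite{CFJK} showed for $C^5$ initial sets in $\R^3$ that a constrained version of the minimizing movements scheme of~\cite{CahnTaylor} converges to the classical solution while the latter exists.
We are not aware of a weak-strong uniqueness theorem for moving surfaces in dimension $d\geq3$, nor of a global existence theorem for a weak formulation of~\eqref{eq:sd} with general initial data.

This paper provides both.
Theorem~\ref{thm:stability} shows that every smooth solution is unique and stable, in every dimension $d\geq2$, within a class of varifold solutions.
No density bound is needed.
The stability constant depends only on $d$ and on one length scale of the smooth solution, and not on the area of the perturbation.
Theorem~\ref{thm:rough} extends the uniqueness statement to $C^{1,\alpha}$ initial surfaces, for every $\alpha>0$.
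Theorem~\ref{thm:existence} shows that a global solution in the same class starts from every set of finite perimeter and finite volume.

One point in the comparison with~\cite{KL} needs care.
The space $H^1(\Sigma)$ is introduced there by an integration by parts formula and is then identified with the closure of the smooth functions.
On singular surfaces the first space can be strictly larger.
Our class contains the solutions of~\cite{KL} defined with the closure, see Lemma~\ref{lem:KL}.
If only the integration by parts formula is imposed, then stability is false even in the plane, see Proposition~\ref{prop:example}.

As in~\cite{KL}, we use the relative energy method of Fischer and Hensel~\cite{FH} and of Fischer, Hensel, Laux and Simon~\cite{FHLS}.
It has also been applied to volume-preserving mean curvature flow~\cite{Laux} and, for $d\leq3$, to the Mullins--Sekerka equation~\cite{FHLS2}.
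The method requires extensions $\xi$ of the normal and $B$ of the velocity of the smooth solution.
For surface diffusion, one must also find a flux on the weak surface which produces the normal velocity $\nu\cdot B$.
In~\cite{KL} this flux comes from a Poisson equation on the weak surface.
It is estimated with a Poincar\'e inequality and the Gauss--Bonnet theorem, and this confines the argument to curves.
We choose instead
\[
  B=\nabla\cdot A,\qquad A=\xi\wedge\nabla(\nabla\cdot\xi).
\]
Since $A$ is skew-symmetric, Stokes' theorem gives $\nu\cdot B=-\div_\Sigma(A\nu)$ on the boundary $\Sigma$ of \emph{every} set.
Hence $A\nu$ is an admissible flux, and the estimate we need becomes pointwise.
The same identity yields a definition of $\nabla_\Sigma H$ that does not mention $H$ and is stable under weak convergence of varifolds.
This is what makes the existence proof possible.
The combination of oriented varifolds with a sharp dissipation inequality is taken from Hensel and Laux~\cite{HL}, see also Hensel and Stinson~\cite{HS}.

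We do not show that our solutions are rectifiable or unique after the first singular time.
In particular, global existence within the smaller class of~\cite{KL} remains open.
We also do not treat the sharp-interface limit of degenerate Cahn--Hilliard equations~\cite{CEN}.

\section{Definitions and notation}\label{sec:definitions}

Let $d\geq2$.
For a set $\Omega$ of finite perimeter $P(\Omega)$ we write $\Sigma=\partial^*\Omega$ for the reduced boundary and $\nu$ for the outer normal.
Balls have positive mean curvature.
For vectors $a,b$ and a unit vector $p$ we set $a\wedge b\coloneqq a\otimes b-b\otimes a$ and $\Pi_p\coloneqq\Id-p\otimes p$.
For a vector field $B$ and a matrix field $S$ we use the conventions $(\nabla B)_{ik}=\partial_kB_i$ and $(\nabla\cdot S)_i=\sum_k\partial_kS_{ik}$.
If $S$ takes values in the space $\Skew$ of skew-symmetric matrices, then $\nabla\cdot S$ is divergence-free and $Sp\perp p$.

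\begin{definition}[Strong solution]\label{def:strong}
  Let $I$ be a compact interval, and let $\Omega^*(t)$, $t\in I$, be uniformly bounded open sets with $C^6$ boundaries $\Sigma^*(t)$.
  Let $\sdist(\cdot,t)$ be the signed distance to $\Sigma^*(t)$, negative in $\Omega^*(t)$.
  We call $\Sigma^*$ a strong solution on $I$ with \emph{regularity scale} $\ell>0$ if $\sdist$ is continuous on $\R^d\times I$ and the following holds.
  On $\mathcal U_\ell\coloneqq\{|\sdist|<\ell\}$ the derivatives $\partial_t\sdist,\nabla\sdist,\dots,\nabla^6\sdist$ exist and are continuous,
  \[
    |\nabla^k\sdist|\leq\ell^{1-k}\quad\text{on $\mathcal U_\ell$ for }2\leq k\leq6,
  \]
  and the normal velocity $V^*=-\partial_t\sdist$ satisfies $V^*=\Delta_{\Sigma^*(t)}H^*$ on $\Sigma^*(t)$.
\end{definition}

By compactness, every embedded classical solution that is continuous in time with values in $C^6$ has a regularity scale.

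An oriented varifold is a finite nonnegative Radon measure $\mu$ on $\R^d\times\Sph$.
We denote its variables by $(x,p)$ and its total mass by $|\mu|$.
The varifold $\mu_\Omega$ of a set $\Omega$ is given by $\int f\,d\mu_\Omega=\int_\Sigma f(x,\nu(x))\dH$.

\begin{definition}[Weak solution]\label{def:weak}
  Let $T\in(0,\infty]$.
  Let $\Omega(t)$ be sets of finite perimeter and finite volume, and let $\mu_t$ be oriented varifolds, both depending measurably on $t\in[0,T)$.
  We call $(\Omega,\mu)$ a weak solution to surface diffusion if there are vector fields $j,g\in L^2(d\mu_t\,dt;\R^d)$ with $j\cdot p=g\cdot p=0$ and the following properties.
  \begin{enumerate}[(i)]
  \item \emph{Compatibility.} For a.e.\ $t$ and all $X\in C^1_c(\R^d;\R^d)$,
    \begin{equation}\label{eq:compat}
      \int p\cdot X\,d\mu_t=\int_{\Omega(t)}\nabla\cdot X\,dx.
    \end{equation}
  \item \emph{Conservation of mass.} For all $\phi\in C^1_c(\R^d\times[0,T))$ and a.e.\ $T'\in(0,T)$,
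    \begin{equation}\label{eq:transport}
      \int_{\Omega(T')}\phi(\cdot,T')\,dx-\int_{\Omega(0)}\phi(\cdot,0)\,dx
      =\int_0^{T'}\Big(\int_{\Omega(t)}\partial_t\phi\,dx+\int j\cdot\nabla\phi\,d\mu_t\Big)dt.
    \end{equation}
  \item \emph{Curvature gradient.} For a.e.\ $t$ and all $S\in C^2_c(\R^d;\Skew)$,
    \begin{equation}\label{eq:curv}
      \int\Pi_p:\nabla(\nabla\cdot S)\,d\mu_t=\int g\cdot Sp\,d\mu_t.
    \end{equation}
  \item \emph{Dissipation.} For a.e.\ $T'\in(0,T)$,
    \begin{equation}\label{eq:energy}
      |\mu_{T'}|\leq E(T')\coloneqq P(\Omega(0))-\frac12\int_0^{T'}\!\!\int\big(|j|^2+|g|^2\big)\,d\mu_t\,dt.
    \end{equation}
  \end{enumerate}
\end{definition}

By~\eqref{eq:compat} we have $P(\Omega(t))\leq|\mu_t|$.
Lemma~\ref{lem:continuity} below therefore allows us to redefine $\Omega(t)$ on a null set of positive times so that $t\mapsto\chi_{\Omega(t)}$ is continuous in $L^1$, and we always do so.
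Then $|\Omega(t)|$ is constant and~\eqref{eq:transport} holds for every $T'$.
By lower semicontinuity, $P(\Omega(t))\leq E(t)$ for every $t$.

We will use Stokes' theorem in the following form.
If $\mu_t$ satisfies~\eqref{eq:compat}, then
\begin{equation}\label{eq:stokes}
  \int f\,p\cdot(\nabla\cdot S)\,d\mu_t=\int\nabla f\cdot Sp\,d\mu_t
  \quad\text{for all }f\in C^1(\R^d),\ S\in C^1_c(\R^d;\Skew).
\end{equation}
For smooth $f$ and $S$ this is~\eqref{eq:compat} for the divergence-free field $X=\nabla\cdot(fS)=f\nabla\cdot S+S\nabla f$.
The general case follows by mollification.

We now compare with~\cite[Def.~2]{KL}.
As in~\cite[Remarks~1 and~2]{KL}, we let $H^1(\Sigma)$ be the closure of $C_c^\infty(\R^d)$ under the norm $\|f\|_{L^2(\Sigma)}+\|\nabla_\Sigma f\|_{L^2(\Sigma)}$.
A solution in that sense is a family of sets of finite perimeter with a distributional mean curvature $H\in H^1(\Sigma(t))$, that is,
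\begin{equation}\label{eq:meancurv}
  \int_{\Sigma}\div_\Sigma X\dH=\int_\Sigma H\nu\cdot X\dH\quad\text{for all }X\in C_c^1(\R^d;\R^d),
\end{equation}
and with a distributional normal velocity $V=\Delta_{\Sigma(t)}\varphi_V$, where $\varphi_V\in H^1(\Sigma(t))$.
It is required to satisfy the integrated form of~\eqref{eq:dissipation} as an inequality, with $j=-\nabla_{\Sigma(t)}\varphi_V$, and a bound on its density ratios.

\begin{lemma}\label{lem:KL}
  Every such family, with or without the density bound, is a weak solution in the sense of Definition~\ref{def:weak}, with $\mu_t=\mu_{\Omega(t)}$, $j=-\nabla_{\Sigma(t)}\varphi_V$ and $g=\nabla_{\Sigma(t)}H$.
\end{lemma}

\begin{proof}
  Properties (i), (ii) and (iv) are immediate.
  Since $S\nu$ is tangential, both sides of~\eqref{eq:stokes} are continuous in $f$ with respect to the norm of $H^1(\Sigma)$.
  We may thus take $f=H$.
  Together with~\eqref{eq:meancurv}, this gives
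  \[
    \int_\Sigma\div_\Sigma(\nabla\cdot S)\dH=\int_\Sigma H\nu\cdot(\nabla\cdot S)\dH=\int_\Sigma\nabla_\Sigma H\cdot S\nu\dH.\qedhere
  \]
\end{proof}

It is even enough that $H\in L^1(\Sigma)$ belongs to $H^1$ on each Jordan boundary of $\Sigma$ in the sense of~\cite{ACMM}.
In that case one applies~\eqref{eq:stokes} on each of them and sums.

\begin{remark}
  A smooth evolution for which $(\Omega,\mu_\Omega)$ is a weak solution solves~\eqref{eq:sd}.
  Indeed, every smooth tangential field $Y$ equals $S\nu$ for $S=Y\wedge\nu$, so~\eqref{eq:curv} forces $g=\nabla_\Sigma H$.
  By~\eqref{eq:transport} we have $V=-\div_\Sigma j$, and hence $\frac{d}{dt}P(\Omega(t))=\int j\cdot g\,d\mu_t$.
  Now~\eqref{eq:energy} reads $\int_0^{T'}\!\int|j+g|^2\,d\mu_t\,dt\leq0$.
\end{remark}

Next we define the calibration and the error functionals.
We fix two smooth functions once and for all.
The first, $\zeta:\R\to[0,1]$, is even, nonincreasing on $[0,\infty)$, supported in $(-1,1)$, and equal to $1-r^2$ for $|r|\leq\frac12$.
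The second, $\theta:\R\to\R$, is odd, nondecreasing, equal to $r$ for $|r|\leq\frac12$, and $\theta'$ is supported in $(-1,1)$.
For a strong solution with regularity scale $\ell$ we set
\begin{equation}\label{eq:calibration}
  \xi\coloneqq\zeta(\sdist/\ell)\nabla\sdist,\quad
  \vartheta\coloneqq\ell\,\theta(\sdist/\ell),\quad
  h\coloneqq\nabla\cdot\xi,\quad
  A\coloneqq\xi\wedge\nabla h,\quad
  B\coloneqq\nabla\cdot A.
\end{equation}
The relative energy, the volume error and the relative dissipation of a weak solution are
\begin{align}
  \cE(t)&\coloneqq E(t)-\int_{\Omega(t)}h\,dx
  =E(t)-P(\Omega(t))+\int_{\Sigma(t)}(1-\nu\cdot\xi)\dH,\label{eq:defE}\\
  \cF(t)&\coloneqq\int_{\R^d}(\chi_{\Omega(t)}-\chi_{\Omega^*(t)})\vartheta\,dx
  =\int_{\Omega(t)\triangle\Omega^*(t)}|\vartheta|\,dx,\notag\\
  \cD(t)&\coloneqq\int\big(|j+\Pi_p\nabla h|^2+|g+Ap|^2\big)\,d\mu_t.\notag
\end{align}
The last integral in~\eqref{eq:defE} is the relative energy used in~\cite{KL}.
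It is at most $\cE(t)$, with equality at $t=0$.
Moreover, \eqref{eq:compat} and~\eqref{eq:energy} give
\begin{equation}\label{eq:Econtrols}
  \int(1-p\cdot\xi)\,d\mu_t\leq\cE(t)\quad\text{for a.e.\ }t.
\end{equation}

The first four estimates in the next lemma are standard, cf.~\cite{FHLS,KL}.
The last one is the reason for our choice of $A$.

\begin{lemma}\label{lem:coercivity}
  Let $\ell=1$ and $e\coloneqq1-p\cdot\xi$. Then for all $p\in\Sph$,
  \begin{equation}\label{eq:coercivity}
    |p-\xi|^2\leq2e,\quad\min\{\sdist^2,1\}\leq4e,\quad|\xi\cdot(p-\xi)|\leq e,\quad
    |\Pi_p\nabla\vartheta|^2\leq2\|\theta'\|_\infty^2e,
  \end{equation}
  and
  \begin{equation}\label{eq:key}
    |Ap+\Pi_p\nabla h|^2\leq8|\nabla h|^2e.
  \end{equation}
\end{lemma}

\begin{proof}
  We have $|p-\xi|^2=2e-(1-|\xi|^2)$.
  This gives the first estimate and also $0\leq1-|\xi|^2\leq2e$.
  The third follows because $\xi\cdot(p-\xi)=(1-|\xi|^2)-e$.
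  The second follows from $e\geq1-\zeta(\sdist)$.
  For the fourth, note that $|\Pi_p\nabla\sdist|^2\leq2(1-|p\cdot\nabla\sdist|)\leq2e$ on $\mathcal U_1$.
  Finally, $Ap=(p\cdot\nabla h)\xi-(p\cdot\xi)\nabla h$, and so
  \[
    Ap+\Pi_p\nabla h=\big(p\cdot(p-\xi)\big)\nabla h-(p\cdot\nabla h)(p-\xi).
  \]
  This vector has length at most $2|\nabla h||p-\xi|$.
\end{proof}

\section{Stability of surface diffusion in any dimension}\label{sec:stability}

Our first main result is the following stability and uniqueness principle.

\begin{theorem}\label{thm:stability}
  For every $d\geq2$ there is a constant $C=C(d)$ with the following property.
  Let $(\Omega,\mu)$ be a weak solution on $[0,T)$, and let $\Sigma^*$ be a strong solution on $[t_0,t_1]\subset[0,T)$ with regularity scale $\ell$.
  Then for all $t\in[t_0,t_1]$,
  \begin{align}
    \cE(t)&\leq\exp\Big(C\frac{t-t_0}{\ell^4}\Big)\cE(t_0),\label{eq:stabE}\\
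    \cE(t)+\frac{\cF(t)}{\ell^2}+\frac14\int_{t_0}^t\cD(t')\,dt'
    &\leq\exp\Big(C\frac{t-t_0}{\ell^4}\Big)\Big(\cE(t_0)+\frac{\cF(t_0)}{\ell^2}\Big).\label{eq:stabEF}
  \end{align}
  In particular, if $t_0=0$ and $|\Omega(0)\triangle\Omega^*(0)|=0$, then $|\Omega(t)\triangle\Omega^*(t)|=0$ for all $t\in[0,t_1]$, and $\mu_t=\mu_{\Omega^*(t)}$ for a.e.\ $t\in[0,t_1]$.
\end{theorem}

A different choice of cutoff functions changes $1-\nu\cdot\xi$ and $|\vartheta|$ only by bounded factors.
By Lemma~\ref{lem:KL}, the theorem therefore contains Theorems~1 and~2 of~\cite{KL}.

Definitions~\ref{def:strong} and~\ref{def:weak} are invariant under the rescaling $(x,t)\mapsto(x/\ell,t/\ell^4)$, where $j$ and $g$ are multiplied by $\ell^2$.
All terms in~\eqref{eq:stabE} and~\eqref{eq:stabEF} scale like an area.
For the rest of this section we thus assume $\ell=1$, and $C$ denotes constants depending only on $d$.
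We write $D_t\coloneqq\partial_t+B\cdot\nabla$.
We first check that $B$ transports $\xi$ and $\vartheta$ with the accuracy required of a calibration in~\cite{FHLS,Laux}.

\begin{lemma}\label{lem:calibration}
  The functions $\xi$, $h$ and $\vartheta$ are $C^1$ in space and time, $A(\cdot,t)\in C^3_c$, and $|\nabla h|+|B|+|\nabla B|+|\nabla^2B|\leq C$.
  There is a function $\lambda$ with $|\lambda|\leq C$ such that
  \begin{align}
    |D_t\xi+(\nabla B)^T\xi-\lambda\xi|&\leq C\min\{|\sdist|,1\},\label{eq:cal1}\\
    \big|D_t|\xi|^2\big|&\leq C\min\{\sdist^2,1\},\label{eq:cal2}\\
    |D_t\vartheta|&\leq C|\vartheta|.\label{eq:cal3}
  \end{align}
\end{lemma}

\begin{proof}
  The fields $h$, $A$ and $B$ contain at most two, three and four derivatives of $\sdist$, respectively.
  This gives the spatial regularity and the bounds.

  Let $\pi^*\coloneqq x-\sdist\nabla\sdist$ be the nearest point projection on $\mathcal U_1$.
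  Fix $(x,t)\in\mathcal U_1$ and $y=\pi^*(x,t)$.
  We have $|\sdist(x,t')-\sdist(y,t')|\leq|x-y|$ for all $t'$, with equality at $t'=t$.
  Hence $\partial_t\sdist=-V^*\circ\pi^*$ at interior times, and by continuity at all times.
  By the equation, $V^*$ is the restriction to $\Sigma^*$ of a polynomial in $\nabla\sdist,\dots,\nabla^4\sdist$.
  Therefore $\partial_t\sdist$ and its first two spatial derivatives are continuous and bounded by $C$ on $\mathcal U_1$.
  In particular $\xi$, $h$ and $\vartheta$ are $C^1$.

  On $\Sigma^*$ we have $\xi=\nu^*$ and $h=H^*$, so that $A\nu^*=-\nabla_{\Sigma^*}H^*$.
  By~\eqref{eq:stokes} for the varifold $\mu_{\Omega^*(t)}$, every $f\in C^1(\R^d)$ satisfies
  \[
    \int_{\Sigma^*}f\,\nu^*\cdot B\dH=-\int_{\Sigma^*}\nabla f\cdot\nabla_{\Sigma^*}H^*\dH=\int_{\Sigma^*}fV^*\dH.
  \]
  Thus $\nu^*\cdot B=V^*$, which means that $w\coloneqq D_t\sdist$ vanishes on $\Sigma^*$.
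  Set $\lambda\coloneqq\nabla\sdist\cdot\nabla w$ on $\mathcal U_1$ and $\lambda\coloneqq0$ elsewhere.
  Then $\nabla w-\lambda\nabla\sdist$ vanishes on $\Sigma^*$ as well.
  Since $|\nabla w|+|\nabla^2w|\leq C$, integration along normal segments gives
  \[
    |w|+|\nabla w-\lambda\nabla\sdist|\leq C|\sdist|\quad\text{on }\mathcal U_1.
  \]
  The three estimates now follow from $|\zeta'(r)|\leq C|r|$ and the identities
  \[
    D_t\xi+(\nabla B)^T\xi=\zeta'(\sdist)w\nabla\sdist+\zeta(\sdist)\nabla w,\qquad
    D_t|\xi|^2=2\zeta(\sdist)\zeta'(\sdist)w,\qquad
    D_t\vartheta=\theta'(\sdist)w
  \]
  on $\mathcal U_1$. Outside $\mathcal U_1$ their left-hand sides vanish.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stability}]
  \emph{Step 1: The relative energy identity.}
  We use~\eqref{eq:transport} with $\phi=h$, extended in time as a $C^1$ function, and~\eqref{eq:compat} with $X=\partial_t\xi$.
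  This shows that $\cE$ is absolutely continuous on $[t_0,t_1]$ and that, for a.e.\ $t$,
  \begin{equation}\label{eq:dE1}
    \frac{d\cE}{dt}=\int\Big(-\frac12|j|^2-\frac12|g|^2-j\cdot\nabla h-p\cdot\partial_t\xi\Big)\,d\mu_t.
  \end{equation}
  We will add two vanishing integrals.
  Since $\nabla\cdot B=0$, equation~\eqref{eq:curv} with $S=A$ reads
  \begin{equation}\label{eq:zero1}
    0=\int\big(-p\cdot\nabla B\,p-g\cdot Ap\big)\,d\mu_t.
  \end{equation}
  Next, as in~\cite{FHLS,KL}, we use $\nabla\cdot(B\wedge\xi)=\nabla B\,\xi-(B\cdot\nabla)\xi+hB$.
  We apply~\eqref{eq:stokes} first with $(f,S)=(1,B\wedge\xi)$ and then with $(f,S)=(h,A)$, and obtain
  \begin{equation}\label{eq:zero2}
    \begin{split}
      0&=\int\big(p\cdot\nabla B\,\xi-p\cdot(B\cdot\nabla)\xi+h\,p\cdot B\big)\,d\mu_t\\
      &=\int\big(p\cdot\nabla B\,\xi-p\cdot(B\cdot\nabla)\xi+\nabla h\cdot Ap\big)\,d\mu_t.
    \end{split}
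  \end{equation}
  The sum of~\eqref{eq:dE1}, \eqref{eq:zero1} and~\eqref{eq:zero2} is
  \begin{align*}
    \frac{d\cE}{dt}={}&\int\Big(-\frac12|j|^2-j\cdot\nabla h-\frac12|g|^2-g\cdot Ap+\nabla h\cdot Ap\Big)\,d\mu_t\\
    &-\int\big(p\cdot\nabla B(p-\xi)+p\cdot D_t\xi\big)\,d\mu_t.
  \end{align*}
  Both $j$ and $Ap$ are orthogonal to $p$.
  In the first line we may therefore replace $\nabla h$ by $\Pi_p\nabla h$ and complete three squares.
  In the second line we write the left factor as $p=(p-\xi)+\xi$.
  We arrive at
  \begin{equation}\label{eq:identity}
    \begin{split}
      \frac{d\cE}{dt}+\frac12\cD={}&\frac12\int|Ap+\Pi_p\nabla h|^2\,d\mu_t-\int(p-\xi)\cdot\nabla B(p-\xi)\,d\mu_t\\
      &-\int\big(D_t\xi+(\nabla B)^T\xi\big)\cdot(p-\xi)\,d\mu_t-\frac12\int D_t|\xi|^2\,d\mu_t.
    \end{split}
  \end{equation}

  \emph{Step 2: The estimate for $\cE$.}
  Each of the four integrands in~\eqref{eq:identity} is bounded in modulus by $C(1-p\cdot\xi)$.
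  For the first this is~\eqref{eq:key}.
  For the second and the fourth it follows from~\eqref{eq:coercivity} and~\eqref{eq:cal2}.
  By~\eqref{eq:cal1}, the third is at most $C|\xi\cdot(p-\xi)|+C\min\{|\sdist|,1\}|p-\xi|$, and~\eqref{eq:coercivity} applies again.
  Using~\eqref{eq:Econtrols}, we conclude that
  \begin{equation}\label{eq:dE}
    \frac{d\cE}{dt}+\frac12\cD\leq C\cE.
  \end{equation}
  Gronwall's lemma gives~\eqref{eq:stabE}.

  \emph{Step 3: The estimate for $\cF$.}
  The function $\vartheta$ is compactly supported up to an additive constant, and $|\Omega(t)|$ is constant.
  Hence $\vartheta$ is admissible in~\eqref{eq:transport}.
  Write $u\coloneqq\chi_{\Omega(t)}-\chi_{\Omega^*(t)}$.
  Since $\vartheta=0$ on $\Sigma^*$, the function $\cF$ is absolutely continuous with
  \[
    \frac{d\cF}{dt}=\int_{\R^d}u\,\partial_t\vartheta\,dx+\int j\cdot\nabla\vartheta\,d\mu_t.
  \]
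  From $B\cdot\nabla\vartheta=\nabla\cdot(\vartheta B)$, \eqref{eq:compat} and~\eqref{eq:stokes} we get
  \[
    \int_{\R^d}u\,B\cdot\nabla\vartheta\,dx=\int\vartheta\,p\cdot B\,d\mu_t=\int\nabla\vartheta\cdot Ap\,d\mu_t.
  \]
  Therefore
  \[
    \frac{d\cF}{dt}=\int_{\R^d}u\,D_t\vartheta\,dx
    +\int\big((j+\Pi_p\nabla h)-(Ap+\Pi_p\nabla h)\big)\cdot\Pi_p\nabla\vartheta\,d\mu_t.
  \]
  By~\eqref{eq:cal3}, Lemma~\ref{lem:coercivity} and Young's inequality, the right-hand side is at most $C\cF+\frac14\cD+C\cE$.
  We add~\eqref{eq:dE} and obtain~\eqref{eq:stabEF} from Gronwall's lemma.

  \emph{Step 4: Uniqueness.}
  If the initial sets agree, then $\cE(0)=\cF(0)=0$, and so $\cE=\cF=0$ on $[0,t_1]$.
  The identity $\cF(t)=0$ means $|\Omega(t)\triangle\Omega^*(t)|=0$.
  By~\eqref{eq:Econtrols}, for a.e.\ $t$ the measure $\mu_t$ is concentrated on $\{x\in\Sigma^*(t),\ p=\nu^*(x,t)\}$.
  Then~\eqref{eq:compat} identifies it as $\mu_{\Omega^*(t)}$.
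\end{proof}

\section{Uniqueness for rough initial surfaces}\label{sec:rough}

Classical solutions exist for initial surfaces that are much less regular than Definition~\ref{def:strong} allows.
Consider a normal graph in a tubular neighborhood of a smooth closed hypersurface, with height function in the little H\"older space of order $1+\alpha$.
By~\cite[Thm.~4.3]{LSS}, it is the initial value of a solution that is continuous in this space and smooth for positive times.
Our second main result shows that weak solutions follow these solutions as well.

\begin{theorem}\label{thm:rough}
  Let $\alpha\in(0,1)$.
  Let $\Omega^*(t)$, $t\in[0,T^*]$, be bounded open sets of class $C^{1,\alpha}$.
  Assume that their boundaries $\Sigma^*(t)$ are parametrized by a family of embeddings of a closed manifold which is continuous on $[0,T^*]$ with values in $C^{1,\alpha}$ and is $C^\infty$ for $t>0$.
  Assume that~\eqref{eq:sd} holds for $t>0$.
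  Then every weak solution on $[0,T)$ with $|\Omega(0)\triangle\Omega^*(0)|=0$ satisfies $|\Omega(t)\triangle\Omega^*(t)|=0$ for all $t\in[0,T^*]\cap[0,T)$, and $\mu_t=\mu_{\Omega^*(t)}$ for a.e.\ such $t$.
\end{theorem}

\begin{proof}
  We may assume $T^*<T$. In this proof, constants may depend on $\Sigma^*$.
  By Lemma~\ref{lem:smoothing} below, there are $c>0$ and $\beta\in(0,\frac14)$ such that $\ell(t)\coloneqq ct^\beta$ is a regularity scale on $[t,T^*]$ for every $t\in(0,T^*)$.
  Let $\cG_\ell\coloneqq\cE+\ell^{-2}\cF$, where $\cE$ and $\cF$ are formed with the scale $\ell$.

  \emph{Step 1: Change of scale.}
  If $\ell\leq\ell'$ are two regularity scales at time $t$, then
  \begin{equation}\label{eq:change}
    \cG_{\ell'}(t)\leq2\cG_\ell(t).
  \end{equation}
  Indeed, $\ell^{-2}|\vartheta|=\ell^{-1}|\theta(\sdist/\ell)|$ is nonincreasing in $\ell$.
  The same is true of $1-\nu\cdot\xi$ where $\nu\cdot\nabla\sdist\geq0$, and elsewhere $1\leq1-\nu\cdot\xi\leq2$ for both scales.
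  The remaining term $E(t)-P(\Omega(t))$ in~\eqref{eq:defE} is nonnegative and does not depend on $\ell$.

  \emph{Step 2: Smallness at small times.}
  Let $t<\min\{1,T^*\}$.
  Since $\int_{\Omega^*(t)}h\,dx=P(\Omega^*(t))$ and $|h|+\ell^{-2}|\vartheta|\leq C/\ell$, we have
  \[
    \cG_{\ell(t)}(t)\leq P(\Omega^*(0))-P(\Omega^*(t))+Ct^{-\beta}|\Omega(t)\triangle\Omega^*(t)|.
  \]
  The function $P(\Omega^*(t))$ is continuous on $[0,T^*]$, and we have $|\nabla_{\Sigma^*}H^*|\leq Ct^{-2\beta}$ and $|V^*|\leq Ct^{-3\beta}$.
  Hence $P(\Omega^*(0))-P(\Omega^*(t))\leq Ct^{1-4\beta}$ by~\eqref{eq:dissipation}, and $|\Omega^*(t)\triangle\Omega^*(0)|\leq Ct^{1-3\beta}$.
  Lemma~\ref{lem:continuity} gives $|\Omega(t)\triangle\Omega(0)|\leq Ct^{1/4}$.
  Altogether,
  \begin{equation}\label{eq:small}
    \cG_{\ell(t)}(t)\leq Ct^{\frac14-\beta}.
  \end{equation}

  \emph{Step 3: Iteration.}
  Fix $0<\tau_0<\min\{1,T^*\}$, and set $\tau_{k+1}\coloneqq\tau_k^{1/(4\beta)}$ and $\ell_k\coloneqq\ell(\tau_k)$.
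  Then $\ell_{k+1}^4=c^4\tau_k$.
  By~\eqref{eq:change} and by Theorem~\ref{thm:stability} on $[\tau_{k+1},\tau_k]$,
  \[
    \cG_{\ell_k}(\tau_k)\leq2\cG_{\ell_{k+1}}(\tau_k)\leq K\cG_{\ell_{k+1}}(\tau_{k+1}),\qquad K\coloneqq2\exp(C/c^4).
  \]
  With~\eqref{eq:small} we obtain $\cG_{\ell_0}(\tau_0)\leq CK^k\tau_k^{1/4-\beta}$ for all $k$.
  Since $\tau_k$ decays doubly exponentially, $\cG_{\ell_0}(\tau_0)=0$.
  Theorem~\ref{thm:stability} now gives $\cG_{\ell_0}=0$ on $[\tau_0,T^*]$.
  As $\tau_0$ can be arbitrarily small, we conclude as in Step~4 of the proof of that theorem.
\end{proof}

\section{Existence of weak solutions}\label{sec:existence}

Our third main result is global existence in the class of Definition~\ref{def:weak}.

\begin{theorem}\label{thm:existence}
  Let $d\geq2$, and let $\Omega_0\subset\R^d$ have finite perimeter and finite volume.
  Then there is a weak solution $(\Omega,\mu)$ on $[0,\infty)$ with $\Omega(0)=\Omega_0$ and $g=-j$.
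\end{theorem}

As in the work of Abels on two-phase flow~\cite{Abels}, we transport the set by smooth divergence-free fields and pass to a limit varifold.
Here the fields come from a Galerkin approximation of~\eqref{eq:curv} in the space of skew-symmetric potentials.

\begin{proof}
  We may assume $|\Omega_0|>0$.
  Choose bounded open sets $\Omega_0^n$ with smooth boundaries such that $|\Omega_0^n\triangle\Omega_0|\to0$ and $P(\Omega_0^n)\to P(\Omega_0)$, see~\cite[Ch.~13]{Maggi}.
  Let $M\coloneqq\sup_nP(\Omega_0^n)$.
  Choose a sequence $S_i\in C_c^\infty(\R^d;\Skew)$ that is dense in $C^2_c(\R^d;\Skew)$ with respect to the $C^2$ norm, and set $B_i\coloneqq\nabla\cdot S_i$.

  \emph{Step 1: Approximate solutions.}
  Fix $n$ and let $\Gamma\coloneqq\partial\Omega_0^n$.
  The unknowns are the position $Y$ and the area-weighted normal $N$.
  They range over the open subset $\{\min_\Gamma|N|>0\}$ of the Banach space $C(\Gamma;\R^d\times\R^d)$.
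  For $1\leq i,k\leq n$ let
  \[
    G_{ik}\coloneqq\int_\Gamma\frac{S_i(Y)N\cdot S_k(Y)N}{|N|}\dH,\qquad
    b_i\coloneqq-\int_\Gamma\frac{N\cdot\nabla B_i(Y)N}{|N|}\dH.
  \]
  The matrix $G$ is positive semidefinite, so we can define $a=a(Y,N)\in\R^n$ by
  \begin{equation}\label{eq:galerkin}
    \Big(G+\frac1n\Id\Big)a=-b.
  \end{equation}
  We consider the ordinary differential equation
  \[
    \partial_tY=\sum_{i=1}^na_iB_i(Y),\qquad\partial_tN=-\sum_{i=1}^na_i\nabla B_i(Y)^TN,
  \]
  where initially $Y$ is the identity and $N$ is the outer unit normal of $\Omega_0^n$.
  The right-hand side is locally Lipschitz, so there is a unique maximal solution.
  It satisfies
  \begin{equation}\label{eq:galerkin-energy}
    \frac{d}{dt}\int_\Gamma|N|\dH=a\cdot b=-a\cdot Ga-\frac1n|a|^2.
  \end{equation}
  In particular $\int|a|^2\,dt\leq nM$.
  We also have $|\partial_tY|\leq C_n|a|$ and $|\partial_tN|\leq C_n|a||N|$.
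  If the maximal time were finite, $|N|$ would thus stay bounded above and away from zero, and $(Y,N)$ would converge to a point of the open set above.
  Hence the solution is global.

  Let $S^n\coloneqq\sum_{i\leq n}a_i(t)S_i$, and let $\Phi_t$ be the flow of $\nabla\cdot S^n$.
  Each $\Phi_t$ is a smooth volume-preserving diffeomorphism, and on $\Gamma$ we have $Y(t)=\Phi_t$ and $N(t)=(\nabla\Phi_t)^{-T}N(0)$.
  Therefore the boundary of $\Omega^n(t)\coloneqq\Phi_t(\Omega_0^n)$ has outer normal $N/|N|$ and area element $|N|\dH$.
  Set $\mu^n_t\coloneqq\mu_{\Omega^n(t)}$ and $j^n\coloneqq S^np$.
  Then $j^n\cdot p=0$.
  By the transport theorem and~\eqref{eq:stokes}, the triple $(\Omega^n,\mu^n,j^n)$ satisfies~\eqref{eq:transport} for all $T'$ and all $\phi\in C^1$.
  Since $a\cdot Ga=\int|j^n|^2\,d\mu_t^n$, identity~\eqref{eq:galerkin-energy} shows that $|\mu^n_t|$ is nonincreasing and
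  \begin{equation}\label{eq:approx-energy}
    |\mu^n_{T'}|+\int_0^{T'}\!\!\int|j^n|^2\,d\mu^n_t\,dt\leq P(\Omega_0^n).
  \end{equation}
  Finally, \eqref{eq:galerkin} says that
  \begin{equation}\label{eq:approx-curv}
    \int\big(\Pi_p:\nabla B_i+j^n\cdot S_ip\big)\,d\mu^n_t=-\frac{a_i(t)}n\quad\text{for }i\leq n.
  \end{equation}
  The right-hand side has norm at most $\sqrt{M/n}$ in $L^2(0,\infty)$.

  \emph{Step 2: Compactness.}
  Lemma~\ref{lem:continuity} gives $|\Omega^n(t)\triangle\Omega^n(t')|\leq CM|t-t'|^{1/4}$.
  We test~\eqref{eq:transport} with a cutoff function that equals $0$ for $|x|\leq R$ and $1$ for $|x|\geq2R$, and find
  \[
    |\Omega^n(t)\cap\{|x|>2R\}|\leq|\Omega_0^n\cap\{|x|>R\}|+CM\sqrt t/R.
  \]
  We also have $P(\Omega^n(t))\leq M$.
  By BV compactness and the Arzel\`a--Ascoli theorem, a subsequence satisfies $\chi_{\Omega^n(t)}\to\chi_{\Omega(t)}$ in $L^1(\R^d)$, locally uniformly in $t$, and $\Omega(0)=\Omega_0$.

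  Along a further subsequence, the measures $\mu^n\coloneqq\mu_t^n\,dt$ and $j^n\mu^n$ converge weakly-$*$ on $\R^d\times\Sph\times(0,\infty)$ to Radon measures $\mu$ and $J$.
  Let $U=\R^d\times\Sph\times(t,t')$.
  Then $\mu(U)\leq\liminf\mu^n(U)\leq M(t'-t)$, so $\mu$ disintegrates as $\mu=\mu_t\,dt$.
  For $\psi\in C_c(U;\R^d)$, the Cauchy--Schwarz inequality gives
  \[
    \int\psi\cdot dJ\leq\|\psi\|_{L^2(\mu)}\liminf_{n\to\infty}\|j^n\|_{L^2(U,\mu^n)}.
  \]
  By the Riesz representation theorem, $J=j\mu$ with $\|j\|_{L^2(U,\mu)}\leq\liminf\|j^n\|_{L^2(U,\mu^n)}$.

  \emph{Step 3: Passage to the limit.}
  The relations $j^n\cdot p=0$, \eqref{eq:compat} and~\eqref{eq:approx-curv} are linear in $\chi_{\Omega^n}$, $\mu^n$ and $j^n\mu^n$, with continuous coefficients.
  After integration against test functions in time they pass to the limit.
  Using countable dense sets of test fields, we obtain $j\cdot p=0$, property~(i), and property~(iii) with $g\coloneqq-j$.
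  Equation~\eqref{eq:transport} passes to the limit in the same way.
  The sharp cutoff in time causes no difficulty, because an interval of length $\delta$ contributes at most $M\sqrt\delta\|\nabla\phi\|_\infty$ to the flux term, uniformly in $n$.

  For $T',\delta>0$, the monotonicity of $|\mu^n_t|$, inequality~\eqref{eq:approx-energy} and the lower semicontinuity from Step~2 give
  \[
    \frac1\delta\int_{T'}^{T'+\delta}|\mu_t|\,dt+\int_0^{T'}\!\!\int|j|^2\,d\mu_t\,dt\leq P(\Omega_0).
  \]
  Letting $\delta\to0$, we obtain~\eqref{eq:energy} at every Lebesgue point $T'$ of $t\mapsto|\mu_t|$.
\end{proof}

\section{Auxiliary results}\label{sec:aux}

We prove the two lemmas used above, and then give the example announced in the introduction.

\subsection{Continuity in time}

\begin{lemma}\label{lem:continuity}
  Let $(\Omega,\mu,j)$ satisfy part (ii) of Definition~\ref{def:weak}.
  Assume that $P(\Omega(0))\leq M$, that $P(\Omega(t))\leq|\mu_t|\leq M$ for a.e.\ $t$, and that $\int_0^T\!\int|j|^2\,d\mu_t\,dt\leq2M$.
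  Then, after a modification on a null set of positive times, $|\Omega(t)|$ is constant, \eqref{eq:transport} holds for all $T'$, and
  \[
    |\Omega(t)\triangle\Omega(t')|\leq C(d)M|t-t'|^{1/4}\quad\text{for all }t,t'\in[0,T).
  \]
\end{lemma}

\begin{proof}
  By separability there is a set $I\ni0$ of full measure on which the perimeter bound holds and~\eqref{eq:transport} holds for all $\phi$.
  Let $t,t'\in I$ and $u\coloneqq\chi_{\Omega(t)}-\chi_{\Omega(t')}$.
  By the Cauchy--Schwarz inequality,
  \[
    \Big|\int_{\R^d}u\phi\,dx\Big|\leq\sqrt2M|t-t'|^{1/2}\|\nabla\phi\|_\infty\quad\text{for all }\phi\in C^1_c(\R^d).
  \]
  Taking for $\phi$ cutoff functions of large balls, we see that $|\Omega(t)|=|\Omega(t')|$.
  Now let $\rho_r$ be a standard mollifier and take $\phi=\rho_r*\psi$ with $\psi\in C_c(\R^d)$ and $|\psi|\leq1$.
  This gives $\|\rho_r*u\|_{L^1}\leq CM|t-t'|^{1/2}/r$.
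  The perimeter bound gives $\|u-\rho_r*u\|_{L^1}\leq2Mr$.
  The choice $r=|t-t'|^{1/4}$ proves the estimate on $I$, and we extend $\chi_{\Omega(t)}$ from $I$ by continuity.
\end{proof}

\subsection{The regularity scale near a rough initial surface}

\begin{lemma}\label{lem:smoothing}
  Let $\Sigma^*$ be as in Theorem~\ref{thm:rough}.
  There are $c>0$ and $\beta\in(0,\frac14)$ such that $ct^\beta$ is a regularity scale on $[t,T^*]$ for every $t\in(0,T^*)$.
\end{lemma}

\begin{proof}
  We combine interior estimates with a standard point selection argument.
  Constants may depend on $\Sigma^*$.
  By compactness there is $r_0\in(0,1]$ such that, for all $t$ and all $x\in\Sigma^*(t)$, the part of $\Sigma^*(t)$ within distance $r_0$ of $x$ is a single graph over the tangent plane at $x$, with a uniform $C^{1,\alpha}$ bound.
  Let $\II$ be the second fundamental form, and let
  \[
    m(t)\coloneqq\max_{0\leq k\leq4}\|\nabla^k\II\|_{L^\infty(\Sigma^*(t))}^{1/(k+1)},\qquad\gamma\coloneqq\frac\alpha{65}.
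  \]

  \emph{Step 1.} We claim that, for $0<r\leq r_0$ and $r^4<t$,
  \begin{equation}\label{eq:improve}
    m\leq2/r\ \text{ on }[t-r^4,t]\quad\Longrightarrow\quad m(t)\leq C_0r^{\gamma-1}.
  \end{equation}
  Fix $x\in\Sigma^*(t)$ and consider the rescaled solution $r^{-1}(\Sigma^*(t+r^4\tau)-x)$ for $\tau\in[-1,0]$.
  Its second fundamental form is bounded together with four derivatives.
  Hence so are the normal velocity and the rate of change of the normal.
  Near the origin the solution is therefore the graph of a function $f$ over the final tangent plane, on a cylinder $\{|y|<c_0\}\times[-c_0^4,0]$ with $c_0=c_0(d)$, and $\|f(\cdot,\tau)\|_{C^6}\leq C$.
  The function $f$ solves
  \[
    \partial_\tau f+q^{ik}(\nabla f)\,q^{ln}(\nabla f)\,\partial_i\partial_k\partial_l\partial_nf=Q(\nabla f,\nabla^2f,\nabla^3f),
  \]
  where $(q^{ik})$ is the inverse metric and $Q$ is smooth.
  Thus $\|\partial_\tau f(\cdot,\tau)\|_{C^2}\leq C$.
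  By interpolation, $\nabla f,\dots,\nabla^5f$ are uniformly Lipschitz with respect to the distance $|y-y'|+|\tau-\tau'|^{1/4}$.

  We differentiate the equation twice in space.
  Each component of $\nabla^2f$ then solves a linear uniformly parabolic equation whose coefficients and right-hand side are smooth functions of $\nabla f,\dots,\nabla^5f$.
  The interior Schauder estimates~\cite{Friedman} give $\|f(\cdot,0)\|_{C^{6,1/2}}\leq C$ on $\{|y|<c_0/2\}$.
  On the other hand, the $C^{1,\alpha}$ bound gives $|f(\cdot,0)|\leq Cr^\alpha$.
  Interpolating between the two bounds yields $\|f(\cdot,0)\|_{C^6}\leq Cr^{\alpha/13}$ on the same ball.
  Hence $r^{k+1}|\nabla^k\II(x,t)|\leq Cr^{\alpha/13}$ for $k\leq4$, which proves~\eqref{eq:improve}.

  \emph{Step 2.} We claim that $m(t)\leq Ct^{-1/4}$.
  Choose $\bar m\geq1/r_0$ with $C_0\bar m^{-\gamma}<1$.
  Suppose that $m(t)\geq\max\{\bar m,2t^{-1/4}\}$ for some $t$, and put $t_0\coloneqq t$.
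  Given $t_i$ with $m(t_i)\geq\bar m$, the conclusion of~\eqref{eq:improve} fails at time $t_i$ for $r=1/m(t_i)$.
  So there is $t_{i+1}\in[t_i-m(t_i)^{-4},t_i]$ with $m(t_{i+1})>2m(t_i)$.
  Since $\sum_im(t_i)^{-4}\leq t/15$, all these times lie in $[t/2,t]$, and the construction never stops.
  This contradicts the boundedness of $m$ on $[t/2,t]$.

  \emph{Step 3.}
  By Step~2, the hypothesis of~\eqref{eq:improve} holds with $r=c_1t^{1/4}$ for a small constant $c_1$.
  Therefore $m(t)\leq Ct^{-\beta}$ with $\beta\coloneqq(1-\gamma)/4$.
  Together with the graph property at scale $r_0$, this shows that $\Sigma^*(t')$ has a tubular neighborhood of radius $ct^\beta$ for all $t'\geq t$.
  There we have $\nabla^2\sdist=(\II\circ\pi^*)(\Id+\sdist\,\II\circ\pi^*)^{-1}$, where $\II$ is viewed as the matrix $\nabla_{\Sigma^*}\nu^*$.
  For small $c$, differentiating this formula gives $|\nabla^k\sdist|\leq Ct^{-\beta(k-1)}$ for $2\leq k\leq6$.
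  The lemma follows after decreasing $c$ once more.
\end{proof}

\subsection{A counterexample for the distributional gradient}

In~\cite{KL} the weak gradient of a function $f$ on $\Sigma$ is first introduced through the identity
\begin{equation}\label{eq:distributional}
  \int_\Sigma X\cdot\nabla_\Sigma f\dH=\int_\Sigma f\,(H\nu\cdot X-\div_\Sigma X)\dH\quad\text{for all }X\in C^1_c(\R^d;\R^d).
\end{equation}
It is known that this notion behaves differently from the closure of the smooth functions at junctions, cf.\ Menne~\cite{Menne}.
We show that it is too weak for a stability theorem.

\begin{proposition}\label{prop:example}
  Let $d=2$, and let $\Sigma^*$ be a strong solution on $[0,T^*]$ such that $\Omega^*(0)$ is strictly convex and not a disc.
  There are bounded sets $\Omega_n$, whose boundaries are finite unions of segments and circular arcs, such that
  \[
    P(\Omega_n)=P(\Omega^*(0)),\qquad|\Omega_n\triangle\Omega^*(0)|\to0.
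  \]
  Each $\partial^*\Omega_n$ has a bounded curvature $H_n$ in the sense of~\eqref{eq:meancurv}, and the gradient of $H_n$ in the sense of~\eqref{eq:distributional} vanishes.
\end{proposition}

Finite unions of arcs have bounded density ratios.
If $H^1(\Sigma)$ were defined by~\eqref{eq:distributional} alone, the constant families $\Omega(t)=\Omega_n$ would thus satisfy all conditions of~\cite[Def.~2]{KL}, with $V=0$.
For these families $\cE(0)+\cF(0)\to0$.
But for $t>0$ the error $\cF(t)$ converges to $\int_{\Omega^*(0)\triangle\Omega^*(t)}|\vartheta|\,dx$, which is positive because $P(\Omega^*(t))<P(\Omega^*(0))$.
So no estimate of the form~\eqref{eq:stabEF} holds in that class.

\begin{proof}
  We identify $\R^2$ with $\mathbb C$.
  Consider a set whose boundary consists of segments and circular arcs which meet only at their endpoints.
  Let $H$ be the curvature of each edge with respect to the outer normal.
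  At a vertex, let $e_k$ be the unit tangents pointing into the adjacent edges, and let $H_k$ be the curvatures of these edges.
  We integrate by parts on each edge.
  This shows that~\eqref{eq:meancurv} holds, and that~\eqref{eq:distributional} holds with $f=H$ and $\nabla_\Sigma f=0$, provided that
  \begin{equation}\label{eq:balance}
    \sum_ke_k=0\quad\text{and}\quad\sum_kH_ke_k=0\quad\text{at every vertex.}
  \end{equation}

  \emph{Step 1: A balanced corner.}
  For $\omega\in(-\pi,\pi)$, let $\Gamma_\omega$ be the circular arc from $-1$ to $1$ that leaves $-1$ in the direction $e^{i\omega}$.
  For $\omega=0$ it is a segment.
  These arcs meet only at $\pm1$.
  As the boundary of a set lying on the side of smaller $\omega$, the arc $\Gamma_\omega$ has curvature $\sin\omega$.
  For $(a,b)$ close to $(\frac\pi6,\frac\pi3)$, consider the increasing angles
  \[
    (\omega_1,\dots,\omega_9)\coloneqq\Big(-\frac{5\pi}6,\,-\frac{2\pi}3,\,-\frac\pi3,\,-\frac\pi6,\,0,\,a,\,b,\,a+\frac\pi2,\,b+\frac\pi2\Big).
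  \]
  They satisfy
  \[
    \sum_{k=1}^9e^{i\omega_k}=1+(1+i)\big(e^{ia}+e^{ib}-e^{i\pi/6}-e^{i\pi/3}\big).
  \]
  By the inverse function theorem, for every small $\sigma>0$ we can choose $(a,b)$ such that this sum equals $e^{i\sigma}$.

  We attach at $-1$ the half-line with direction $-e^{i\sigma}$, and at $1$ its mirror image in the imaginary axis.
  For small $\sigma$ the half-lines point out of all the discs determined by the arcs $\Gamma_{\omega_k}$, so they meet these arcs only at $\pm1$.
  The two half-lines and $\Gamma_{\omega_1}$ form a curve that divides the plane into two components.
  Let $W_\sigma$ be the union of the lower component with the four regions between $\Gamma_{\omega_{2k}}$ and $\Gamma_{\omega_{2k+1}}$, $k=1,\dots,4$.
  Its curvature is $0$ on the half-lines and $(-1)^{k+1}\sin\omega_k$ on $\Gamma_{\omega_k}$.

  At the vertex $-1$, the first condition in~\eqref{eq:balance} holds by the choice of $(a,b)$.
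  For the second we compute
  \[
    \sum_{k=1}^9(-1)^{k+1}\sin\omega_k\,e^{i\omega_k}=\frac1{2i}\Big(\sum_{k=1}^9(-1)^{k+1}e^{2i\omega_k}-1\Big)=0.
  \]
  Indeed, the terms with indices $(1,3)$, $(2,4)$, $(6,8)$ and $(7,9)$ cancel in pairs, since the angles differ by $\frac\pi2$, and the term with $k=5$ equals $1$.
  By symmetry, \eqref{eq:balance} also holds at the vertex $1$.
  Outside a fixed ball, $W_\sigma$ coincides with a convex wedge of exterior angle $2\sigma$.
  Inside this ball its perimeter is bounded uniformly in $\sigma$.

  \emph{Step 2: Approximation.}
  We inscribe in $\Sigma^*(0)$ convex polygons whose mesh size tends to zero.
  They converge to $\Omega^*(0)$ in measure and in perimeter, and their exterior angles tend to zero uniformly.
  Near each corner, of exterior angle $2\sigma$, we replace the polygon by a small similar copy of $W_\sigma$.
  We take the copies so small that the modified regions are disjoint and the total change of area and perimeter tends to zero.
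  The resulting sets satisfy~\eqref{eq:balance}.
  Finally we dilate them, by factors tending to $1$, to make their perimeters equal to $P(\Omega^*(0))$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Abels}
H.~Abels.
On generalized solutions of two-phase flows for viscous incompressible fluids.
\emph{Interfaces Free Bound.}, 9:31--65, 2007.

\bibitem{AFJM}
E.~Acerbi, N.~Fusco, V.~Julin, and M.~Morini.
Nonlinear stability results for the modified Mullins--Sekerka and the surface diffusion flow.
\emph{J. Differential Geom.}, 113:1--53, 2019.

\bibitem{ACMM}
L.~Ambrosio, V.~Caselles, S.~Masnou, and J.-M.~Morel.
Connected components of sets of finite perimeter and applications to image processing.
\emph{J. Eur. Math. Soc.}, 3:39--92, 2001.

\bibitem{CEN}
J.~W.~Cahn, C.~M.~Elliott, and A.~Novick-Cohen.
The Cahn--Hilliard equation with a concentration dependent mobility: motion by minus the Laplacian of the mean curvature.
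\emph{European J. Appl. Math.}, 7:287--301, 1996.

\bibitem{CahnTaylor}
J.~W.~Cahn and J.~E.~Taylor.
Surface motion by surface diffusion.
\emph{Acta Metall. Mater.}, 42:1045--1063, 1994.

\bibitem{CFJK}
M.~Cicalese, N.~Fusco, V.~Julin, and A.~Kubin.
Consistency for the surface diffusion flat flow in three dimensions.
arXiv:2502.13556, 2025.

\bibitem{EG}
C.~M.~Elliott and H.~Garcke.
Existence results for diffusive surface motion laws.
\emph{Adv. Math. Sci. Appl.}, 7:467--490, 1997.

\bibitem{EMS}
J.~Escher, U.~F.~Mayer, and G.~Simonett.
The surface diffusion flow for immersed hypersurfaces.
\emph{SIAM J. Math. Anal.}, 29:1419--1433, 1998.

\bibitem{FH}
J.~Fischer and S.~Hensel.
Weak-strong uniqueness for the Navier--Stokes equation for two fluids with surface tension.
\emph{Arch. Ration. Mech. Anal.}, 236:967--1087, 2020.

\bibitem{FHLS}
J.~Fischer, S.~Hensel, T.~Laux, and T.~M.~Simon.
The local structure of the energy landscape in multiphase mean curvature flow: weak-strong uniqueness and stability of evolutions.
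arXiv:2003.05478, 2020.

\bibitem{FHLS2}
J.~Fischer, S.~Hensel, T.~Laux, and T.~M.~Simon.
A weak-strong uniqueness principle for the Mullins--Sekerka equation.
arXiv:2404.02682, 2024.

\bibitem{Friedman}
A.~Friedman.
Interior estimates for parabolic systems of partial differential equations.
\emph{J. Math. Mech.}, 7:393--417, 1958.

\bibitem{GigaIto}
Y.~Giga and K.~Ito.
On pinching of curves moved by surface diffusion.
\emph{Commun. Appl. Anal.}, 2:393--405, 1998.

\bibitem{HL}
S.~Hensel and T.~Laux.
A new varifold solution concept for mean curvature flow: convergence of the Allen--Cahn equation and weak-strong uniqueness.
arXiv:2109.04233, 2021.

\bibitem{HS}
S.~Hensel and K.~Stinson.
Weak solutions of Mullins--Sekerka flow as a Hilbert space gradient flow.
\emph{Arch. Ration. Mech. Anal.}, 248, Paper No.~8, 2024.

\bibitem{KL}
M.~Kroemer and T.~Laux.
A uniqueness and stability principle for surface diffusion.
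\emph{Interfaces Free Bound.}, online first, 2026, DOI 10.4171/IFB/575.
All definitions and statements are quoted from the preprint arXiv:2212.12487.

\bibitem{Laux}
T.~Laux.
Weak-strong uniqueness for volume-preserving mean curvature flow.
arXiv:2205.13040, 2022.

\bibitem{LSS}
J.~LeCrone, Y.~Shao, and G.~Simonett.
The surface diffusion and the Willmore flow for uniformly regular hypersurfaces.
\emph{Discrete Contin. Dyn. Syst. Ser. S}, 13, 2020. arXiv:1901.00208.

\bibitem{Maggi}
F.~Maggi.
\emph{Sets of Finite Perimeter and Geometric Variational Problems}.
Cambridge University Press, 2012.

\bibitem{Menne}
U.~Menne.
Weakly differentiable functions on varifolds.
\emph{Indiana Univ. Math. J.}, 65:977--1088, 2016.

\bibitem{Mullins}
W.~W.~Mullins.
Theory of thermal grooving.
\emph{J. Appl. Phys.}, 28:333--339, 1957.

\bibitem{Wheeler}
G.~Wheeler.
Pinchoff by surface diffusion.
arXiv:2608.21882, 2026.

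\end{thebibliography}

\end{document}
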